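\documentclass[11pt,twoside]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
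\newtheorem*{ex*}{Example}

\title[$R$-equivalence and zero-cycles in $p$-adic families]
{$R$-equivalence and zero-cycles in $p$-adic families of rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Two rational points of a proper variety $X$ over a field $K$ are
$R$-equivalent if they can be joined by a chain of morphisms $\Pj^1\to X$
defined over $K$. When $K$ is a local field and $X$ is smooth and separably
rationally connected, Koll\'ar proved that the set of classes $X(K)/R$ is
finite \cite{Ko99}. This leads one to ask what happens when the equations of
$X$ are perturbed: Is the number of classes locally constant in a $p$-adic
family, and is the same true of the order of the group $A_0(X)\subset\CH_0(X)$
of classes of degree zero? Koll\'ar raised both questions in
\cite[Remark~4]{Ko04}, and expected positive answers. We prove that the answers
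are positive, over every complete discretely valued field, and on a
neighborhood which works for all finite extensions at once:

\begin{thm*}[\ref{thm:families}]
Let $K$ be a complete discretely valued field, and let $X\to B$ be a smooth
projective morphism of $K$-schemes of finite type with separably rationally
connected fibers. Then every $y\in B(K)$ has a neighborhood $\Omega$ in the
valuation topology such that
$$
X_y(L)/R\simeq X_{y'}(L)/R \qquad\text{and}\qquad
\CH_0((X_y)_L)\simeq \CH_0((X_{y'})_L)
$$
for every $y'\in\Omega$ and every finite extension $L/K$. The second
isomorphism preserves degrees.
\end{thm*}

The closest earlier results are those of \cite{Ko04}. If $X_y$ has a smooth
model with separably rationally connected special fiber, Koll\'ar shows that
$X_y(K)/R$ is determined by that fiber, and that the same holds for
$\CH_0(X_y)$ when the residue field is perfect. This extends his work with
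Szab\'o on finite residue fields \cite{KS03}. With no hypothesis on the
reduction, he shows that $|X_y(K)/R|$ is upper semicontinuous when $K$ is local.
For zero-cycles, the part prime to the residue characteristic can also be
studied through the \'etale cohomology of a regular model \cite{SS10}. To our
knowledge, local constancy was not known in general for either invariant.

Upper semicontinuity only requires deforming finitely many curves from $X_y$ to
the nearby fibers. For the opposite inequality, one must bring back to $X_y$
curves whose degrees may grow without bound as $y'$ tends to $y$. We do this by
means of a form of Hensel's lemma in which the precision depends neither on the
degree nor on the genus of the curve. To state it, let $\XX$ be a projective
scheme over a noetherian ring $\Lambda$, which becomes smooth with separably
rationally connected fibers after inverting an element $\Delta$. Call a
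$\Lambda$-algebra admissible if it is a complete discrete valuation ring in
which $\Delta$ is neither zero nor a unit.

\begin{thm*}[\ref{thm:lift}]
There is an integer $a$, depending only on $\XX$ and $\Delta$, with the
following property. Let $\CC$ be a regular flat projective curve over an
admissible ring, and let $c>2a$. Then for every morphism
$g\colon\CC/\Delta^{c+3a}\to\XX$, there is a rational map
$\CC\dashrightarrow\XX$ which is defined and congruent to $g$ modulo $\Delta^c$
at all but finitely many points of the special fiber.
\end{thm*}

Since the constant does not depend on the admissible ring, we can also compare
fields of different characteristics.

\begin{thm*}[\ref{thm:close}]
Let $O$ and $O'$ be admissible rings with perfect residue fields, and with
fraction fields $K$ and $K'$. An isomorphism of $\Lambda$-algebras
$O/\Delta^{5a+1}\simeq O'/\Delta^{5a+1}$ induces a bijection
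$\XX(K)/R\simeq\XX(K')/R$.
\end{thm*}

We first show that every integral point of $\XX$ lies on enough rational curves
with uniformly bounded denominators (Proposition~\ref{prop:uniform}). This
follows from Koll\'ar's theorem on large fields by an ultraproduct argument of
the kind used in \cite{BDLD79}. We then attach such curves to the special fiber
of $\CC$. Attaching rational teeth to a curve is an idea of Koll\'ar, Miyaoka
and Mori \cite{KMM92}, and Graber, Harris and Starr observed that teeth can make
the obstruction group vanish \cite{GHS03}. Rational curves are used in a similar
way to correct approximate holomorphic sections in \cite{DGX26}. In our setting
the obstruction group need not vanish, but it is killed by $\Delta^a$, and this
is enough for a successive approximation to converge. The results on
$R$-equivalence and zero-cycles are deduced in the last two sections.


\section{Rational curves through an integral point}

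\subsection{Families with bad reduction}

A morphism $f\colon\Pj^1\to X$ to a smooth variety is \emph{very free} if
$H^1(\Pj^1,f^*T_X(-2))=0$. A smooth, projective, geometrically connected variety
is \emph{separably rationally connected} if it has a very free curve over the
algebraic closure. In characteristic zero this is the same as being rationally
connected.

Throughout the paper we fix a noetherian ring $\Lambda$, an element
$\Delta\in\Lambda$, and a system $F=(F_1,\dots,F_l)$ of forms in
$\Lambda[Y_0,\dots,Y_M]$. We write $\XX\subset\Pj^M_\Lambda$ for the subscheme
$F=0$, and $J$ for the Jacobian matrix of $F$. We assume that $\XX$ is smooth
over $\Lambda[1/\Delta]$, with separably rationally connected fibers. Nothing is
assumed about the fibers over $\Delta=0$.

\begin{defn}
A $\Lambda$-algebra $O$ is \emph{admissible} if it is a complete discrete
valuation ring in which the image of $\Delta$ is neither zero nor a unit.
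\end{defn}

If $K$ is the fraction field of an admissible ring $O$, then $\XX(K)=\XX(O)$, so
we may speak of congruences between $K$-points. The valuation ring $O_L$ of a
finite extension $L/K$ is again admissible.

\begin{defn}
Let $A$ be a $\Lambda$-algebra. A vector $Y\in A^{M+1}$ is \emph{primitive} if
one of its coordinates is a unit, and it is a \emph{solution} if $F(Y)=0$. A
\emph{curve of degree $D$ through} a solution $Y$ is an expression
$$
\varphi(u)=Y+\varphi_1u+\dots+\varphi_Du^D,\qquad \varphi_i\in A^{M+1},
$$
such that $F(\varphi(u))=0$ in $A[u]$. Its \emph{tangent vector} is $\varphi_1$.
\end{defn}

The integer $D$ is part of the data, and we allow $\varphi_D=0$. The tangent
vector satisfies $J(Y)\varphi_1=0$.

Recall that a field $\kappa$ is \emph{large} if the rational points are dense on
every irreducible $\kappa$-variety with a smooth rational point. A field with a
nontrivial henselian valuation is large \cite[2.3]{Ko99}. We will use the
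following two results.

\begin{thm}[\cite{Ko99}, Thm.~1.4 and Rem.~1.10]\label{thm:kollar}
Let $X$ be a smooth projective separably rationally connected variety over a
large field $\kappa$. For every $x\in X(\kappa)$ there is a very free
$\kappa$-morphism $f\colon\Pj^1\to X$ with $f(0)=x$.
\end{thm}

\begin{thm}[\cite{Ko96}, II.1.7; see also \cite{Ko99}, Prop.~2.2]\label{thm:hom}
Let $W\to S$ be smooth and projective, let $Z\subset\Pj^1_S$ be finite and flat
over $S$, and fix an $S$-morphism $Z\to W$. The scheme of morphisms $\Pj^1\to W$
extending it is smooth over $S$ at every point $f$ such that
$H^1(\Pj^1,f^*T_{W/S}(-Z))=0$.
\end{thm}

The hypothesis of Theorem~\ref{thm:hom} holds if $f$ is very free and $Z$ has
degree at most $2$.

\subsection{Newton's method}

For an ideal $\fh$ of a polynomial ring and a point $z$ with coordinates in $A$,
we write $\fh(z)$ for the ideal of $A$ generated by the values of $\fh$ at $z$.

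\begin{lem}[\cite{El73}, 0.2 and Lemme~1]\label{lem:elkik}
Let $\Lambda_0$ be a noetherian ring and let $G$ be a finite system of
polynomials in $\Lambda_0[z_1,\dots,z_s]$. There is an ideal $\fh\supset(G)$,
whose zero set is the locus where $G=0$ is not smooth over $\Lambda_0$, with the
following property. Let $A$ be a noetherian $\Lambda_0$-algebra which is
complete with respect to a nonzerodivisor $\Delta$. If $z\in A^s$ satisfies
$\Delta^a\in\fh(z)$ and $G(z)\equiv0\bmod\Delta^\nu$ with $\nu>2a$, then
$G(z')=0$ for some $z'\equiv z\bmod\Delta^{\nu-a}$.
\end{lem}

Since $1+\Delta A$ consists of units, the condition $\Delta^a\in\fh(z)$ can be
checked modulo $\Delta^{a+1}$.

We apply the lemma in two situations. In the first, $\Lambda_0=\Lambda$ and
$G=F$, and we denote the ideal by $\fh_0$. The cone $F=0$ is smooth wherever
some $\Delta Y_j$ is invertible. We may therefore fix $a_0\ge1$ such that
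$(\Delta Y_j)^{a_0}\in\fh_0$ for all $j$. In the second,
$\Lambda_0=\Lambda[Y]/(F)$, the variables are the coordinates of
$\varphi_1,\dots,\varphi_D$, and $G$ consists of the coefficients of
$F(Y+\varphi_1u+\dots+\varphi_Du^D)$. Here $D\geq 1$, and we denote the ideal by
$\fh_D$.

\begin{defn}
A curve $\varphi$ of degree $D\ge1$ through $Y$ is \emph{$a$-flexible} if
$\Delta^a\in\fh_D(\varphi)$. The curve $(1+u)Y$ is also declared to be
$a$-flexible.
\end{defn}

\begin{cor}\label{cor:newton}
Let $A$ be a noetherian $\Lambda$-algebra which is $\Delta$-adically complete
and in which $\Delta$ is a nonzerodivisor. Let $a\ge a_0$ and $\nu>2a$.
\begin{enumerate}
\item If $Y\in A^{M+1}$ is primitive and $F(Y)\equiv0\bmod\Delta^\nu$, then there
is a solution $Z\equiv Y\bmod\Delta^{\nu-a}$.
\item Let $Z\in A^{M+1}$ be a solution, and let $\psi$ be an $a$-flexible curve
over $A/\Delta^\nu$ through the image of $Z$. Then there is an $a$-flexible
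curve $\varphi$ over $A$ through $Z$, of the same degree, with
$\varphi\equiv\psi\bmod\Delta^{\nu-a}$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is Lemma~\ref{lem:elkik} for $\fh_0$. In part (2), if $\psi=(1+u)Z$, we
take $\varphi=(1+u)Z$. Otherwise we regard $A$ as a $\Lambda[Y]/(F)$-algebra by
means of $Z$, and apply Lemma~\ref{lem:elkik} to any lift of
$\psi_1,\dots,\psi_D$. The result is $a$-flexible because $\nu-a\ge a+1$.
\end{proof}

\subsection{Curves with bounded denominators}

The next proposition is the only place where we use rational connectedness.

\begin{prop}\label{prop:uniform}
There is an integer $a\ge a_0$ such that the following statements hold for every
admissible ring $O$, with fraction field $K$, and every primitive solution
$Y\in O^{M+1}$.
\begin{enumerate}
\item There are finitely many $a$-flexible curves through $Y$, with tangent
vectors $v_0,\dots,v_r$, such that for all $c\ge 0$ and $z\in O^{M+1}$,
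$$
J(Y)z\equiv0\bmod\Delta^c\quad\Longrightarrow\quad
\Delta^az\in Ov_0+\dots+Ov_r+\Delta^cO^{M+1}.
$$
\item If $Y'$ is a solution with $Y'\equiv Y\bmod\Delta^a$, then $[Y]$ and $[Y']$
are $R$-equivalent in $\XX(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements become weaker as $a$ increases. Suppose that no $a$ works. For
each $i\ge a_0$ choose $O_i$, $Y_i$ and a solution
$Y_i'\equiv Y_i\bmod\Delta^i$ for which (1) or (2) fails with $a=i$. Let $O^*$ be
the ultraproduct of the $O_i$ along a nonprincipal ultrafilter, and let $Y,Y'$ be
the resulting solutions over $O^*$.

The ring $O^*$ is a henselian valuation ring, and $\fp=\bigcap_j\Delta^jO^*$ is a
prime ideal. The localization $V=O^*_\fp=O^*[1/\Delta]$ and the quotient
$O^*/\fp$ are again henselian valuation rings. As $\Delta$ is neither zero nor a
unit in $O^*/\fp$, the residue field $\kappa$ of $V$ has a nontrivial henselian
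valuation, and so it is large. The scheme $\XX_V$ is smooth over $V$, with
separably rationally connected fibers. The points $[Y]$ and $[Y']$ have the same
reduction $x\in\XX(\kappa)$. By Theorem~\ref{thm:kollar} there is a very free
curve $f\colon\Pj^1_\kappa\to\XX_\kappa$ with $f(0)=x$.

Lift $f(\infty)$ to a point $x_\infty\in\XX(V)$. By Theorem~\ref{thm:hom} with
$Z=\{0,\infty\}$, and since $V$ is henselian, $f$ lifts to a morphism
$\Pj^1_V\to\XX_V$ joining $[Y]$ to $x_\infty$. It also lifts to one joining
$[Y']$ to $x_\infty$. These two morphisms are described by finitely many elements
of the fraction field of $O^*$, subject to finitely many equations and
inequations. By \L o\'s's theorem, $[Y_i]$ and $[Y_i']$ are $R$-equivalent for
almost all $i$.

We turn to (1). By Theorem~\ref{thm:hom} with $Z=2\cdot\{0\}$, taking the
derivative at $0$ is a smooth morphism from the space of very free curves with
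$0\mapsto x$ to the tangent space $T_x\XX_\kappa$. The source is smooth and has
the $\kappa$-point $f$. Since $\kappa$ is large, there are very free
$\kappa$-curves $f_1,\dots,f_r$ through $x$ whose derivatives form a basis of
$T_x\XX_\kappa$. Lift them to morphisms $\Pj^1_V\to\XX_V$ sending $0$ to $[Y]$.
The lifts are given by curves $\varphi^1,\dots,\varphi^r$ through $Y$ with
coefficients in $V$, where the degree $D_j$ of $\varphi^j$ is that of $f_j$.
Replacing $u$ by $\Delta^bu$ for a large $b$ is an automorphism of $\Pj^1_V$, so
we may assume that all the coefficients lie in $O^*$. Put $\varphi^0=(1+u)Y$, and
let $v_j$ be the tangent vector of $\varphi^j$.

Over the punctured cone, the curves of degree $D$ without base points on $\Pj^1$
form an open subscheme of the scheme of all curves of degree $D$. This subscheme
is the scheme of morphisms of degree $D$ with prescribed value at $0$. By
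Theorem~\ref{thm:hom} with $Z=\{0\}$, we obtain $\fh_{D_j}(\varphi^j)V=V$ for
$j\ge1$.

Because the cone $F=0$ is smooth over $V$ along $Y$, the kernel and the image of
$J(Y)\colon V^{M+1}\to V^l$ are direct summands. The kernel is spanned by
$v_0=Y,v_1,\dots,v_r$, as this is true over $\kappa$. Hence there are linear
forms $\lambda_j$ and a matrix $Q$ over $V$ with
$\id=\sum v_j\lambda_j+Q\,J(Y)$. Clearing denominators, we find an integer $a_1$,
and new $\lambda_j$ and $Q$ with entries in $O^*$, such that
$$
\Delta^{a_1}\in\fh_{D_j}(\varphi^j)\quad(1\le j\le r),\qquad
\Delta^{a_1}\id=\sum_{j=0}^rv_j\lambda_j+Q\,J(Y).
$$
Together with $F(\varphi^j)=0$, these conditions amount to finitely many
polynomial identities in $O^*$. They therefore hold in $O_i$ for almost all $i$,
and they imply (1) with $a=a_1$. Taking such an $i\ge a_1$ for which $[Y_i]$ and
$[Y'_i]$ are also $R$-equivalent, we obtain a contradiction.
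\end{proof}

From now on, $a$ denotes an integer as in Proposition~\ref{prop:uniform}.


\section{Lifting curves from a thickened special fiber}

\subsection{Setup and choice of teeth}

Let $O$ be an admissible ring. By a \emph{model} over $O$ we mean a regular
integral scheme $\CC$ of dimension $2$ which is flat and projective over $O$. We
write $\CC_\nu$ for the subscheme $\Delta^\nu=0$, and $\widehat\CC$ for the
$\Delta$-adic completion. All of these have the same underlying space $E$, which
is that of the special fiber. We do not assume that the special fiber is reduced.

For the whole of this section we fix a model $\CC$, an integer $c>2a$, a finite
set $\Sigma$ of closed points of $E$, and a $\Lambda$-morphism
$$
g\colon\CC_{c+3a}\to\XX.
$$
The line bundle $g^*\OO(1)$ lifts to a line bundle $\LL$ on $\widehat\CC$, since
$H^2$ vanishes on the one-dimensional space $E$. The morphism $g$ is given by a
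vector $\overline Y$ of $M+1$ sections of $\LL/\Delta^{c+3a}$. We will only use
affine open sets $U\subset E$ on which one of these sections is a generator. On
each of them we trivialize $\LL$, so that $\overline Y$ becomes a primitive
vector. Corollary~\ref{cor:newton} applies to the ring
$\Gamma(U,\OO_{\widehat\CC})$.

On the projective curve $\CC_c$ we consider the coherent sheaf
$$
\TT=\{z\in(\LL/\Delta^c)^{M+1}\mid J(\overline Y)z=0\}.
$$

Let $w$ be the generic point of a component of $E$. The completed local ring
$\widehat\OO_{\CC,w}$ is admissible. By Corollary~\ref{cor:newton}(1), there is a
solution over this ring which is congruent to $\overline Y$ modulo
$\Delta^{c+2a}$. Take the curves through it given by
Proposition~\ref{prop:uniform}(1), and reduce them modulo $\Delta^{c+2a}$. Their
coefficients then lie in the stalk of $\OO_{\CC_{c+2a}}$ at $w$. They therefore
extend to $a$-flexible curves through $\overline Y$ over an affine neighborhood
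$U_w$ of $w$ in $\CC_{c+2a}$, which we take to be disjoint from the other
components.

We do this for every $w$, and list all the resulting curves as
$(\psi_\alpha)_{\alpha\in I_0}$. We call them the \emph{teeth}. Let $w(\alpha)$ be
the generic point to which $\psi_\alpha$ belongs, and let
$v_\alpha\in\TT(U_{w(\alpha)})$ be its tangent vector modulo $\Delta^c$. By
construction,
\begin{equation}\label{eq:span}
\Delta^a\TT_w\subset\sum_{w(\alpha)=w}\OO_{\CC_c,w}\,v_\alpha
\qquad\text{for every $w$.}
\end{equation}

Choose distinct closed points $P_\alpha\in U_{w(\alpha)}\setminus\Sigma$ for
$\alpha\in I_0$. Choose an affine neighborhood $U_\alpha\subset U_{w(\alpha)}$ of
$P_\alpha$ which contains none of the other chosen points, and on which there is
a function $h_\alpha\in\Gamma(U_\alpha,\OO_{\widehat\CC})$ vanishing exactly at
$P_\alpha$. Complete these sets to a finite affine cover
$(U_\alpha)_{\alpha\in I}$ of $E$ by adding sets which contain none of the chosen
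points. Thus no intersection $U_\alpha\cap U_\beta$ with $\alpha\neq\beta$
contains a chosen point. Put $A_\alpha=\Gamma(U_\alpha,\OO_{\widehat\CC})$.

The functions $h_\alpha$ define effective Cartier divisors $H_\alpha$ on
$\widehat\CC$. They restrict to Cartier divisors on each $\CC_\nu$, since
$\CC_\nu$ has no embedded points. We put $H=\sum H_\alpha$.

\subsection{The obstruction group}

For $m\ge0$, let $\TT_m\subset(\LL(mH)/\Delta^c)^{M+1}$ be the coherent subsheaf
which equals $\TT$ away from the points $P_\alpha$, and which is generated by
$\TT$ and $h_\alpha^{-m}v_\alpha$ on $U_\alpha$ for $\alpha\in I_0$.

\begin{lem}\label{lem:H1}
If $m$ is large enough, then $\Delta^aH^1(E,\TT_m)=0$.
\end{lem}

\begin{proof}
Fix $\alpha\in I_0$, and let $\II\subset\OO_{\CC_c}$ be the ideal of the reduced
complement of $U_{w(\alpha)}$. For large $n$, the section $v_\alpha$ extends to a
homomorphism $\II^n\to\TT$ \cite[Ex.~III.3.7]{Ha77}, and $\II^n$ is supported on
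the closure of $w(\alpha)$. Since $\II$ is trivial near $P_\alpha$, this
homomorphism extends to
$$
\II^n(mH_\alpha)\to\TT_m.
$$
The divisor $H_\alpha$ is ample on the closure of $w(\alpha)$, so
$H^1(E,\II^n(mH_\alpha))=0$ for large $m$.

Let $\GG\subset\TT_m$ be the sum of the images of these maps over all
$\alpha\in I_0$. The functor $H^1$ is right exact on $E$, so $H^1(E,\GG)=0$ and
$H^1(E,\TT_m)=H^1(E,\TT_m/\GG)$. By \eqref{eq:span}, multiplication by $\Delta^a$
on $\TT_m/\GG$ factors through a sheaf with finite support. It therefore induces
zero on $H^1$.
\end{proof}

We fix such an $m$. It depends on $g$, but it will play no part in the estimates
below.

\subsection{Successive approximation}

\begin{defn}\label{def:approx}
Let $\nu\ge c+2a$. An \emph{approximation of order $\nu$} consists of
\begin{itemize}
\item for each $\alpha\in I$, a solution $Z_\alpha\in A_\alpha^{M+1}$ with
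$Z_\alpha\equiv\overline Y\bmod\Delta^c$;
\item for each $\alpha\in I_0$, an $a$-flexible curve $\varphi_\alpha$ through
$Z_\alpha$, of the same degree as $\psi_\alpha$ and congruent to it modulo
$\Delta^c$, and an element $u_\alpha\in\Delta^ch_\alpha^{-m}A_\alpha$.
\end{itemize}
We put $Y_\alpha=\varphi_\alpha(u_\alpha)$ for $\alpha\in I_0$, and
$Y_\alpha=Z_\alpha$ otherwise. We require that
$Y_\alpha\equiv Y_\beta\bmod\Delta^\nu$, as sections of $\LL^{M+1}$ on
$U_\alpha\cap U_\beta$, whenever $\alpha\neq\beta$.
\end{defn}

Each $Y_\alpha$ satisfies $F(Y_\alpha)=0$ exactly. On the intersections
$U_\alpha\cap U_\beta$ the functions $h_\alpha$ are units. So on these sets
$u_\alpha$ is divisible by $\Delta^c$, and
$Y_\alpha\equiv\overline Y\bmod\Delta^c$.

\begin{lem}\label{lem:step}
Given an approximation of order $\nu$, there is an approximation of order $\nu+1$
whose data $Z_\alpha$, $\varphi_\alpha$ and $h_\alpha^mu_\alpha$ are congruent to
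the given ones modulo $\Delta^{\nu-2a}$.
\end{lem}

\begin{proof}
Write $Y_\alpha-Y_\beta=\Delta^\nu\mu_{\alpha\beta}$ on $U_\alpha\cap U_\beta$.
Taylor's formula gives
$$
0=F(Y_\alpha)-F(Y_\beta)\equiv\Delta^\nu J(Y_\beta)\mu_{\alpha\beta}
\bmod\Delta^{2\nu}.
$$
As $\nu\ge c$, the $\mu_{\alpha\beta}$ reduce modulo $\Delta^c$ to a \v{C}ech
cocycle with values in $\TT$. By Lemma~\ref{lem:H1}, we can write
\begin{equation}\label{eq:coboundary}
\Delta^a\mu_{\alpha\beta}\equiv t_\alpha-t_\beta\bmod\Delta^c,
\qquad t_\alpha=z_\alpha+s_\alpha v_\alpha.
\end{equation}
Here $z_\alpha\in A_\alpha^{M+1}$ satisfies
$J(\overline Y)z_\alpha\equiv0\bmod\Delta^c$, and
$s_\alpha\in h_\alpha^{-m}A_\alpha$. The term $s_\alpha v_\alpha$ is absent if
$\alpha\notin I_0$.

Put $\varepsilon=\Delta^{\nu-a}$. We modify the data on one set $U_\alpha$ at a
time, and drop the index $\alpha$. Since $\nu-a\ge c$, we have
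$F(Z-\varepsilon z)\equiv0\bmod\Delta^{\nu-a+c}$. Corollary~\ref{cor:newton}(1)
gives a solution $Z'$ with
$$
Z'\equiv Z-\varepsilon z\bmod\Delta^{\nu-2a+c}.
$$
Note that $\nu-2a+c\ge\nu+1$.

Suppose that $\alpha\in I_0$. Modulo $\Delta^{\nu-a}$, the curve $\varphi$ passes
through $Z'$. By Corollary~\ref{cor:newton}(2), there is an $a$-flexible curve
$\varphi'$ through $Z'$ with $\varphi'\equiv\varphi\bmod\Delta^{\nu-2a}$. Put
$u'=u-\varepsilon s$. Since $\nu-2a\ge c$, the new data satisfy the congruences
modulo $\Delta^c$ in Definition~\ref{def:approx}. We have
$$
\varphi'(u')-\varphi(u)=(Z'-Z)+\sum_{i\ge1}(\varphi'_i-\varphi_i)u'^{\,i}
+\sum_{i\ge1}\varphi_i\,(u'^{\,i}-u^i).
$$
On $U_\alpha\cap U_\beta$, both $u$ and $u'$ are divisible by $\Delta^c$. The
first sum is therefore divisible by $\Delta^{\nu-2a+c}$. In the second sum, the
terms with $i\ge2$ are divisible by $\varepsilon\Delta^c$, and the term with $i=1$
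is congruent to $-\varepsilon sv$ modulo $\varepsilon\Delta^c$.

For every $\alpha\in I$ we thus obtain
$Y_\alpha'\equiv Y_\alpha-\varepsilon t_\alpha\bmod\Delta^{\nu+1}$ on each
$U_\alpha\cap U_\beta$. By \eqref{eq:coboundary},
$$
Y'_\alpha-Y'_\beta\equiv\Delta^\nu\mu_{\alpha\beta}
-\varepsilon\Delta^a\mu_{\alpha\beta}=0\bmod\Delta^{\nu+1}.\qedhere
$$
\end{proof}

The degrees of the teeth and the orders of the poles stay fixed in this process,
which makes its limit algebraic.

\begin{thm}\label{thm:lift}
Let $\CC$ be a model over an admissible ring, let $\Sigma$ be a finite set of
closed points of its special fiber, and let $c>2a$. For every $\Lambda$-morphism
$g\colon\CC_{c+3a}\to\XX$, there are an open set $\UU\subset\CC$ and a
$\Lambda$-morphism $\tilde g\colon\UU\to\XX$ such that
\begin{enumerate}
\item $\UU$ contains $\Sigma$, the generic fiber, and all but finitely many
points of the special fiber;
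\item $\tilde g$ and $g$ agree on $\UU\cap\CC_c$.
\end{enumerate}
\end{thm}

\begin{proof}
By Corollary~\ref{cor:newton}(1) there are solutions
$Z_\alpha\equiv\overline Y\bmod\Delta^{c+2a}$. By Corollary~\ref{cor:newton}(2)
there are $a$-flexible curves $\varphi_\alpha\equiv\psi_\alpha\bmod\Delta^{c+a}$
through them. With $u_\alpha=0$, these form an approximation of order $c+2a$.

Apply Lemma~\ref{lem:step} repeatedly. The data $Z_\alpha$, $\varphi_\alpha$ and
$h_\alpha^mu_\alpha$ converge $\Delta$-adically. In the limit, the vectors
$Y_\alpha$ agree on all intersections. If $D$ is the largest degree of a tooth,
they glue to a vector $Y$ of $M+1$ sections of $\LL(DmH)$ on $\widehat\CC$, with
$F(Y)=0$. By Grothendieck's existence theorem \cite[5.1.4]{EGA3}, this line bundle
and these sections come from $\CC$.

Away from the points $P_\alpha$ we have $Y\equiv\overline Y\bmod\Delta^c$. Hence
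$Y$ defines a rational map $\tilde g\colon\CC\dashrightarrow\XX$ which is defined,
and congruent to $g$ modulo $\Delta^c$, at every point of $E$ other than the
$P_\alpha$. It is also defined on the generic fiber, since this is a regular
curve and $\XX$ is projective. We take for $\UU$ the complement of the points
$P_\alpha$.
\end{proof}


\section{\texorpdfstring{$R$}{R}-equivalence and zero-cycles}

In this section we apply Theorem~\ref{thm:lift} with $c=2a+1$ to two fibers of
$\XX$ over the same field. We put
$$
N=5a+1.
$$

\subsection{Congruent fibers}

Let $O$ be a complete discrete valuation ring with fraction field $K$. Let
$y\colon\Lambda\to O$ be a homomorphism which makes $O$ admissible, and let
$y'\colon\Lambda\to O$ be a second homomorphism with
$$
y'\equiv y\bmod y(\Delta)^N.
$$
Then $y(\Delta)$ and $y'(\Delta)$ generate the same ideal, so $y'$ is admissible
as well and congruences modulo powers of $\Delta$ are unambiguous. The base
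changes $\XX_y,\XX_{y'}\subset\Pj^M_O$ coincide modulo $\Delta^N$. We write $X$
and $X'$ for their generic fibers.

\begin{defn}
Let $L/K$ be a finite extension. Two points $x\in X(L)$ and $x'\in X'(L)$ are
\emph{close} if they have the same image in $\Pj^M(O_L/\Delta^a)$.
\end{defn}

\begin{lem}\label{lem:close}
Every $x\in X(L)$ is close to some point of $X'(L)$, and any two points of
$X'(L)$ which are close to $x$ are $R$-equivalent.
\end{lem}

\begin{proof}
Represent $x$ by a primitive vector in $O_L^{M+1}$. It satisfies the equations of
$X'$ modulo $\Delta^N$, so the first statement follows from
Corollary~\ref{cor:newton}(1). Two points close to $x$ can be represented by
primitive solutions which are congruent modulo $\Delta^a$. The second statement
is then Proposition~\ref{prop:uniform}(2) for the ring $O_L$.
\end{proof}

\begin{lem}\label{lem:curves}
Let $C$ be a regular integral projective curve over $K$, let $S$ be a finite set
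of closed points of $C$, and let $g\colon C\to X$ be a $K$-morphism. Then there
is a $K$-morphism $g'\colon C\to X'$ such that the $K(P)$-points $g(P)$ and
$g'(P)$ are close for all $P\in S$.
\end{lem}

\begin{proof}
Take any projective flat $O$-scheme with generic fiber $C$, form the closure of
the graph of $g$, and resolve the singularities of this excellent surface
\cite{Li78}. We obtain a model $\CC$ with generic fiber $C$ on which $g$ extends
to a morphism $\CC\to\XX_y$. Its reduction is a morphism $\CC_N\to\XX_{y'}$.

Each $P\in S$ extends to a morphism $\Spec O_{K(P)}\to\CC$. Let $\Sigma$ be the
set of images of the closed points. Apply Theorem~\ref{thm:lift}, with the
$\Lambda$-algebra structure $y'$, and let $g'$ be the generic fiber of
$\tilde g$. The morphisms $\Spec O_{K(P)}\to\CC$ land in $\UU$, so $g(P)$ and
$g'(P)$ are congruent modulo $\Delta^{2a+1}$.
\end{proof}

Both lemmas remain true with the roles of $X$ and $X'$ exchanged.

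\begin{thm}\label{thm:congruent}
Sending a point to a close point induces a bijection $X(K)/R\to X'(K)/R$ and a
degree-preserving isomorphism $\CH_0(X)\to\CH_0(X')$.
\end{thm}

\begin{proof}
Lemma~\ref{lem:close} gives a well-defined map $X(K)\to X'(K)/R$. By
Lemma~\ref{lem:curves} with $C=\Pj^1$ and $S=\{0,\infty\}$, it factors through
$X(K)/R$. Since closeness is symmetric, the map in the other direction is its
inverse.

For a finite extension $L/K$ and an $L$-point $\xi$ of $X$ or $X'$, let
$\langle\xi\rangle$ denote the zero-cycle $\xi_*[\Spec L]$, which has degree
$[L:K]$. Given a closed point $x$ of $X$, regard it as a $K(x)$-point, choose a
close point $x'\in X'(K(x))$, and put
$$
\theta([x])=\langle x'\rangle\in\CH_0(X').
$$
Since $R$-equivalent points are rationally equivalent, this does not depend on
the choice of $x'$. We extend $\theta$ linearly to all zero-cycles. It preserves
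degrees.

We claim that
\begin{equation}\label{eq:theta}
\theta\langle\xi\rangle=\langle\xi'\rangle
\qquad\text{whenever $\xi\in X(L)$ and $\xi'\in X'(L)$ are close.}
\end{equation}
Let $x$ be the closed point underlying $\xi$. Then $x'_L$ is close to $\xi$, so it
is $R$-equivalent to $\xi'$ over $L$. Both sides of \eqref{eq:theta} are
therefore equal to $[L:K(x)]\langle x'\rangle$.

Rational equivalence on $X$ is generated by the cycles $g_*\dv(\rho)$, where
$g\colon C\to X$ is as in Lemma~\ref{lem:curves} and $\rho\in K(C)^\times$. Write
$\dv(\rho)=\sum_{P\in S}n_P[P]$, and let $g'$ be given by that lemma. By
\eqref{eq:theta},
$$
\theta(g_*\dv(\rho))=\sum_{P\in S}n_P\langle g'(P)\rangle=g'_*\dv(\rho)=0
\quad\text{in }\CH_0(X').
$$
So $\theta$ factors through $\CH_0(X)$. By \eqref{eq:theta} and symmetry, the
homomorphism defined in the same way from $X'$ to $X$ is its inverse.
\end{proof}

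\begin{ex*}
Let $\Lambda$ be the polynomial ring over $\ZZ$ in the $20$ coefficients of a
cubic form in four variables, and let $\Delta$ be the discriminant. Smooth cubic
surfaces are geometrically rational, so they are separably rationally connected
in every characteristic. There is thus an absolute constant $N$ with the
following property. Let $X$ be a smooth cubic surface over any complete
discretely valued field, given by an integral equation whose discriminant
$\Delta$ is not a unit. Then changing the equation by a multiple of $\Delta^N$
changes neither $X(K)/R$ nor $\CH_0(X)$.
\end{ex*}

\subsection{Local constancy in families}

We can now answer Koll\'ar's questions.

\begin{thm}\label{thm:families}
Let $K$ be a complete discretely valued field, and let $X\to B$ be a smooth
projective morphism of $K$-schemes of finite type with separably rationally
connected fibers. Then every $y\in B(K)$ has a neighborhood $\Omega$ in the
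valuation topology such that
$$
X_y(L)/R\simeq X_{y'}(L)/R \qquad\text{and}\qquad
\CH_0((X_y)_L)\simeq \CH_0((X_{y'})_L)
$$
for every $y'\in\Omega$ and every finite extension $L/K$. The second
isomorphism preserves degrees.
\end{thm}

\begin{proof}
Let $O$ be the valuation ring of $K$, and let $\pi$ be a uniformizer. We may
assume that $B$ is affine and that $X$ is closed in $\Pj^M_B$. Choose generators
$b_1,\dots,b_s$ of the $K$-algebra $K[B]$, scaled so that $b_i(y)\in O$. Put
$\Lambda=O[b_1,\dots,b_s]$ and $\Delta=\pi$, so that $\Lambda[1/\Delta]=K[B]$.
After multiplication by a power of $\pi$, the equations of $X$ have coefficients
in $\Lambda$. They define a scheme $\XX$ to which the preceding results apply,
with some constant $N$. Let
$$
\Omega=\{y'\in B(K)\mid b_i(y')-b_i(y)\in\pi^NO\text{ for all $i$}\}.
$$
For $y'\in\Omega$ and $L/K$ finite, the homomorphisms $\Lambda\to O_L$ defined by
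$y$ and $y'$ are congruent modulo $\Delta^N$. The result follows from
Theorem~\ref{thm:congruent} over $L$.
\end{proof}

\begin{cor}
If $K$ is a nonarchimedean local field, then the functions $y\mapsto|X_y(K)/R|$
and $y\mapsto|A_0(X_y)|$ are locally constant on $B(K)$.
\end{cor}


\section{Changing the ground field}

Following Krasner and Deligne \cite{De84}, one may compare two discretely valued
fields whose valuation rings are isomorphic modulo a high power of the maximal
ideal. In this section we make such a comparison for $R$-equivalence. The
additional step is to transport the source of a rational curve from one ring to
the other.

\subsection{Models of the projective line}

Let $O$ and $O'$ be complete discrete valuation rings with perfect residue fields,
uniformizers $\pi$ and $\pi'$, and fraction fields $K$ and $K'$. Fix an
isomorphism $O/\pi^n\simeq O'/\pi'^n$ with $n\ge2$, and let $k$ be the common
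residue field.

\begin{lem}\label{lem:transport}
Let $\CC$ be obtained from $\Pj^1_O$ by successive blow-ups of closed points.
There is a model $\CC'$ over $O'$ with generic fiber $\Pj^1_{K'}$, together with
an isomorphism $\CC/\pi^n\simeq\CC'/\pi'^n$ over the given one. Moreover, the
reduction of any section of $\CC$ lifts to a section of $\CC'$.
\end{lem}

\begin{proof}
Suppose first that $k$ has characteristic $p>0$ and that $p$ is a uniformizer of
$O$. Then the same holds for $O'$, and both rings are $W(k)$. The given
isomorphism lifts to an isomorphism $O\simeq O'$, and there is nothing to prove.

In all other cases $O/\pi^2\simeq k[\epsilon]/(\epsilon^2)$. Let $C_0$ be the
special fiber of $\CC$. Since $R\Gamma(\CC,\OO)=O$, we have $H^0(C_0,\OO)=k$ and
$H^1(C_0,\OO)=0$. The curve $C_0$ is a local complete intersection. Let
$\mathbb L$ be its cotangent complex over $k$, and put
$T^1=\mathcal{E}xt^1(\mathbb L,\OO_{C_0})$. Then
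$\Ext^2(\mathbb L,\OO_{C_0})=H^1(C_0,T^1)$.

The first-order deformation $\CC/\pi^2$ defines a global section of $T^1$. We
claim that this section generates $T^1$. The sheaf vanishes at the smooth points.
Near a singular closed point, $C_0$ is a hypersurface $f=0$ in a smooth surface,
because $k$ is perfect, and the deformation has the form $f+\epsilon f_1=0$. As
$\CC$ is regular, $\CC/\pi^2$ has embedding dimension $2$, which forces $f_1$ to
be a unit. This proves the claim. Thus $T^1$ is a quotient of $\OO_{C_0}$, and
$\Ext^2(\mathbb L,\OO_{C_0})=0$.

This group contains the obstructions to lifting $\CC/\pi^n$ successively to flat
schemes over $O'/\pi'^j$ for $j>n$ \cite[III.2.1]{Il71}. An ample line bundle
lifts as well, since $H^2(C_0,\OO)=0$. By \cite[5.4.5]{EGA3}, we obtain a flat
projective lift $\CC'$ over $O'$. It is connected. It is also regular, because its
embedding dimension at a closed point is determined modulo $\pi'^2$.

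A section of the regular scheme $\CC$ lies in the smooth locus of
$\CC\to\Spec O$, so its reduction lifts to $\CC'$ by Hensel's lemma. In
particular, the generic fiber of $\CC'$ has a smooth rational point. By
semicontinuity it satisfies $H^0(\OO)=K'$ and $H^1(\OO)=0$, so it is a projective
line.
\end{proof}

\subsection{Close fields}

We return to the scheme $\XX$ and the constant $N=5a+1$.

\begin{thm}\label{thm:close}
Let $O$ and $O'$ be admissible rings with perfect residue fields, and with
fraction fields $K$ and $K'$. An isomorphism of $\Lambda$-algebras
$O/\Delta^N\simeq O'/\Delta^N$ induces a bijection $\XX(K)/R\simeq\XX(K')/R$.
\end{thm}

\begin{proof}
Call $x\in\XX(O)$ and $x'\in\XX(O')$ close if they agree over
$O/\Delta^a\simeq O'/\Delta^a$. The proof of Lemma~\ref{lem:close} applies without
change, and gives a map $\XX(K)\to\XX(K')/R$.

A morphism $g\colon\Pj^1_K\to\XX_K$ extends to an iterated blow-up $\CC$ of
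$\Pj^1_O$. Let $\CC'$ be given by Lemma~\ref{lem:transport}, where
$(\pi^n)=(\Delta^N)$. Let $\sigma_0$ and $\sigma_\infty$ be sections of $\CC'$
lifting the reductions of the sections $0$ and $\infty$ of $\CC$. Apply
Theorem~\ref{thm:lift} to $\CC'_N\simeq\CC_N\to\XX$, with $c=2a+1$ and with
$\Sigma$ consisting of the closed points of $\sigma_0$ and $\sigma_\infty$. We
obtain a morphism $\Pj^1_{K'}\to\XX_{K'}$ whose values at $\sigma_0$ and
$\sigma_\infty$ are close to $g(0)$ and $g(\infty)$. The map therefore factors
through $\XX(K)/R$, and it is bijective by symmetry.
\end{proof}

\begin{ex*}
Let $X$ be a smooth cubic surface over $\FF_q((t))$, given by an integral equation
whose discriminant has valuation $\delta>0$. Let $K'$ be a $p$-adic field with
residue field $\FF_q$ and absolute ramification index at least $N\delta$, where
$N$ is the constant of the previous example. Then
$O_{K'}/\pi'^{N\delta}\simeq\FF_q[t]/t^{N\delta}$. Any lift of the equation through
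this isomorphism defines a smooth cubic surface $X'$ over $K'$ with
$X'(K')/R\simeq X(\FF_q((t)))/R$.
\end{ex*}

\begin{rem}
Lemma~\ref{lem:transport} uses the vanishing of $H^1(C_0,\OO)$, so we have not
proved the analogue of Theorem~\ref{thm:close} for $\CH_0$. The constant $a$ comes
from an ultraproduct, and the argument gives no explicit value for it. Finally,
Theorem~\ref{thm:families} identifies the groups $A_0(X_y)$ for nearby $y$, but it
neither uses nor proves that they are finite.
\end{rem}


\end{document}
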